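\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Imm}{\operatorname{Im}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cI}{\mathcal{I}}

\begin{document}

\centerline{\Large Dual equations and the hydrodynamic limit}
\vskip .2cm
\centerline{\Large of the quantum Toda chain.}
\vskip 1cm
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Generalized hydrodynamics predicts how an integrable system of $N$ particles
evolves over times of order $N$. We prove this prediction for the open quantum
Toda chain, at fixed $\hbar$, at every density and for all macroscopic times.
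The initial state needs a macroscopic profile and two moment bounds, and no local
equilibrium is assumed. The positions and the local distribution of rapidities
converge to limits given by a convex variational formula, whose kernel is the
quantum two-body scattering shift. The proof rests on the difference equation
satisfied by Whittaker functions in their spectral variables, and on its
fractional powers.
\end{abstract}

\section{Introduction.}

The quantum inverse problem asks for the local operators of an integrable model
in terms of its separated variables. Babelon solved it for the Toda chain
\cite{Ba1}, and deduced that Whittaker functions obey difference equations in
their spectral variables \cite{Ba2}. The evolution of the open chain is diagonal
in these variables, so the equations determine in principle the motion of every
particle. We ask what this motion is when the number of particles is large.

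The conjectured answer is generalized hydrodynamics \cite{CDY,BCDF}, whose form
for the classical and quantum Toda chains is described in \cite{Sp}. It has been
proved for some classical systems, among them hard rods \cite{BDS} and the
box-ball system \cite{CS}. Building on \cite{Ag}, Aggarwal and Nicoletti
\cite{AN} recently proved it for the classical Toda lattice, with independent
random initial data of small density. On the quantum side, an exact transport
equation is known for the Calogero model \cite{BE}. For the Lieb--Liniger gas,
Doyon and H\"ubner \cite{DH} proposed several routes to a microscopic derivation
and pointed out the steps missing from each. We know of no published proof for a
quantum model whose scattering shift depends on the rapidities.

In this paper we prove the conjecture for the open quantum Toda chain
(Theorems \ref{main} and \ref{pde}). Here neither the eigenvectors of a numerical
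Lax matrix, used in \cite{Ag,AN}, nor Bethe wave functions are available, and
the dual equation takes their place. It first gives an operator form of the
interlacing of eigenvalues. Its fractional powers then give operators $D_N$ which
evolve freely, and which are exact sums of contributions of the individual
particles. For large $N$ this sum becomes the change of coordinates that
linearizes the hydrodynamic equations.

That change of coordinates, and the solution by height functions, come from
\cite{DSY,HD}. The idea of using freely evolving position operators, together
with the commutativity of macroscopic observables, was put forward in \cite{DH}.
Our variational formula is of the type found by Lax and Levermore \cite{LL}.

\section{The open Toda chain and its hydrodynamics.}

On $L^2(\R^N)$, with $p_j=-i\partial/\partial q_j$, let
\[
H=\frac12\sum_{j=1}^N p_j^2+\sum_{j=1}^{N-1}V_j,\qquad V_j=e^{q_j-q_{j+1}} .
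\]
Any other value of $\hbar$ reduces to $\hbar=1$ by shifting $q_j$ by
$2j\log\hbar$ and rescaling time. Scalar products are antilinear in the first
argument.

For an interval $I=[a,b]$ of labels, let $A_I(u)$ be the sum, over all tilings of
$I$ by single sites $j$ and pairs $\{j,j+1\}$, of the product of the weights
$u-p_j$ and $-V_j$. Thus $A_\emptyset=1$ and
\[
A_{[a,b]}(u)=(u-p_b)A_{[a,b-1]}(u)-V_{b-1}A_{[a,b-2]}(u),
\]
the last term being absent when $a=b$. The coefficients of $A_I(u)$ are the
commuting Hamiltonians of the subchain $I$. In their spectral representation,
recalled in Section \ref{whit}, $A_I(u)=\prod_j(u-\lambda_j)$ with real
\emph{rapidities} $\lambda_j$. We set
\[
F_I(h)=\sum_j h(\lambda_j),\qquad F_n=F_{[1,n]},\qquad F_0=0 .
\]
For instance $F_I(\lambda)$ is the momentum of the subchain and
$F_I(\lambda^2/2)=H_I$ is its energy. With $\psi=\Gamma'/\Gamma$, the two-body
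scattering shift is
\begin{equation}\label{phi}
\varphi(\lambda)=\psi(1+i\lambda)+\psi(1-i\lambda)
=\varphi(0)+2\int_0^\infty\frac{1-\cos\kappa\lambda}{e^\kappa-1}\,d\kappa .
\end{equation}

A \emph{profile} consists of a real function $Q$ on $(0,1)$ and a positive
measure $\rho$ on $(0,1)\times\R$ with the following properties. The first
marginal of $\rho$ is Lebesgue measure, $\int\lambda^2d\rho<\infty$, and
\begin{equation}\label{Y}
Y(x,\lambda)=Q(x)+\int\varphi(\lambda-\mu)\,\cN(x,d\mu),\qquad
\cN(x,d\mu)=\rho\big((0,x]\times d\mu\big),
\end{equation}
is nondecreasing in $x$ for every real $\lambda$. Then $Q$ has at most countably
many discontinuities, and we disregard its values there. We write $\cN(x;h)$ for
the integral of $h$ against $\cN(x)$. The \emph{free density} $\sigma$ of the
profile is the image of $\rho$ under $(x,\lambda)\mapsto(Y(x,\lambda),\lambda)$.

We say that unit vectors $\Omega_N\in L^2(\R^N)$ \emph{have the profile}
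$(Q,\rho)$ if, for every continuity point $x$ of $Q$ and every bounded continuous
$h$,
\begin{equation}\label{conv}
\frac{q_{\lfloor xN\rfloor}}{N}\to Q(x)\ \text{ in probability},\qquad
\Big\|\Big(\frac{F_{\lfloor xN\rfloor}(h)}{N}-\cN(x;h)\Big)\Omega_N\Big\|\to0 .
\end{equation}
The monotonicity of $Y$ is no restriction: we shall see that it follows from
eq.(\ref{conv}) and the bounds (\ref{bounds}) below.

\begin{theorem}\label{main}
Suppose that
\begin{equation}\label{bounds}
\|H^{1/2}\Omega_N\|^2\le CN,\qquad \sum_j\|q_j\Omega_N\|^2\le CN^3,
\end{equation}
and that $\Omega_N$ has a profile, with free density $\sigma_0$. Then for every
real $t$ the states $e^{-iNtH}\Omega_N$ have a profile $(Q_t,\rho_t)$. It is the
only profile whose free density is the image $\sigma_t$ of $\sigma_0$ under
$(y,\lambda)\mapsto(y+t\lambda,\lambda)$. Explicitly,
\begin{equation}\label{var}
\int_0^xQ_t=\min_\omega\Big\{\int(y+t\lambda)\,\omega(dy,d\lambda)
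-\frac12\iint\varphi(\lambda-\mu)\,\omega(dy,d\lambda)\,\omega(dy',d\mu)\Big\},
\end{equation}
where $\omega$ runs over the measures of mass $x$ with $0\le\omega\le\sigma_0$,
and $\cN_t(x)$ is the $\lambda$-marginal of every minimizer.
\end{theorem}

Mixed states are included, since an auxiliary Hilbert space on which all
operators act trivially changes nothing in the proof. Higher conserved charges
are treated in Corollary \ref{charges}.

The free transport of $\sigma$ is generalized hydrodynamics in integrated form
\cite{DSY}. It needs no regularity. For continuous data it gives the
differential form.

\begin{theorem}\label{pde}
Suppose also that $\sigma_0$ has a density $s(y,\lambda)$, continuous in $y$,
with $\int(1+\lambda^2)\sup_y s(y,\lambda)\,d\lambda<\infty$. Near any point
$(x,t)$ at which $\int s(Y_t(x,\lambda)-t\lambda,\lambda)\,d\lambda>0$, the
functions $Q$ and $\cN$ are $C^1$, the latter with values in
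$L^1((1+|\lambda|)d\lambda)$. The stretch $\nu=\partial_xQ$, the velocity
$\bar v=\partial_tQ$, the density $\rho=\partial_x\cN$ and the current
$j=-\partial_t\cN$ satisfy
\begin{equation}\label{ghd}
\begin{gathered}
\partial_t\nu=\partial_x\bar v,\qquad \partial_t\rho+\partial_xj=0,\qquad
\bar v=\int\lambda\rho\,d\lambda,\\
(\nu+\varphi*\rho)\,j=(\lambda-\bar v+\varphi*j)\,\rho .
\end{gathered}
\end{equation}
\end{theorem}

Where $\nu\neq0$ one may take $Q$ as the space coordinate and write
$\rho=\nu\rho_{\rm p}$, $j=(v-\bar v)\rho_{\rm p}$. Then eqs.(\ref{ghd}) take
the usual form
\[
\partial_t\rho_{\rm p}+\partial_Q(v\rho_{\rm p})=0,\qquad
v(\lambda)=\lambda+\int\varphi(\lambda-\mu)\rho_{\rm p}(\mu)
\big(v(\mu)-v(\lambda)\big)\,d\mu .
\]

The hypotheses of Theorem \ref{main} hold, for example, for slowly varying arrays
of wave packets, with spacing of either sign.

\begin{proposition}\label{product}
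Let $x\mapsto\nu(x)\in\R$ and $x\mapsto\chi_x\in L^2(\R)$ be piecewise continuous
on $[0,1]$, with $\|\chi_x\|=1$ and
$|\nu(x)|+\|p\chi_x\|+\|e^{|q|}\chi_x\|\le C$. Put
$c_j=\sum_{k\le j}\nu(k/N)$. Then $\Omega_N=\prod_j\chi_{j/N}(q_j-c_j)$ satisfies
eq.(\ref{bounds}) and has a profile.
\end{proposition}

Theorem \ref{pde} and Proposition \ref{product} are proved in the Appendix.

\section{Whittaker functions and the dual equation.}\label{whit}

Let $w_\lambda(q)$, $\lambda\in\mathbb C^n$, be the Whittaker function of the
chain $[1,n]$, and let
\[
m_n(\lambda)=\frac1{(2\pi)^nn!}\prod_{j\ne l}\frac1{\Gamma(i(\lambda_j-\lambda_l))}
=\frac1{(2\pi)^nn!}\prod_{j<l}
\frac{(\lambda_j-\lambda_l)\sinh\pi(\lambda_j-\lambda_l)}{\pi}.
\]
We use three known facts.

\begin{itemize}
\item \textbf{The Mellin--Barnes recursion} \cite{KL}. One has
$w_\lambda=e^{i\lambda q}$ for $n=1$, and
\begin{equation}\label{MB}
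w_\lambda(q)=\int w_\mu(q_1,\dots,q_{n-1})\,e^{iq_n(\sum\lambda_l-\sum\mu_j)}
\prod_{j,l}\Gamma(i(\lambda_l-\mu_j))\,m_{n-1}(\mu)\,d\mu ,
\end{equation}
where all $\mu_j$ run over a horizontal line above the $\lambda_l$. The integral
converges absolutely, locally uniformly in $q$. Moreover
$A_{[1,n]}(u)w_\lambda=\prod_j(u-\lambda_j)w_\lambda$.

\item \textbf{Givental's integral} \cite{Gi,Ko} shows that $w_\lambda$ is entire
in $\lambda$, that $\overline{w_\lambda}=w_{-\bar\lambda}$, and that
$|w_\lambda|\le w_{i\Imm\lambda}$. The function $w_\lambda$ is symmetric in
$\lambda$.

\item \textbf{The Plancherel theorem} \cite{Wa,Ko}. The transform
$\hat\zeta(\lambda)=\int w_{-\lambda}\,\zeta\,dq$ is unitary from $L^2(\R^n)$ onto
the symmetric functions in $L^2(\R^n,m_n)$.
\end{itemize}

The transform defines $F_n(h)$, and likewise $F_I(h)$, as multiplication
operators. All powers of $H_I$ are essentially self-adjoint on $C_c^\infty$
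\cite{Ch}, and $\lambda_j^2\le2H_I$. Hence $C_c^\infty$ is a core for every
symmetric polynomial in the rapidities.

In our conventions the first of the dual equations of \cite{Ba2} reads
\begin{equation}\label{dual}
e^{q_n}w_\lambda=\sum_{j=1}^n\ \prod_{l\neq j}\frac1{i(\lambda_j-\lambda_l)}\;
w_{\lambda-ie_j},
\end{equation}
where $e_j$ is the $j$-th unit vector. Indeed, the shift multiplies the integrand
of eq.(\ref{MB}) by $e^{q_n}\prod_k i(\lambda_j-\mu_k)$, and
$\sum_j\prod_k(\lambda_j-\mu_k)/\prod_{l\ne j}(\lambda_j-\lambda_l)=1$.

\subsection{Positivity.}

Write $X=e^{q_n}$. Let $\cG$ be the space of vectors whose transform is entire
and, for every $M$, is $O(e^{-M|\lambda|})$ in the tube $|\Imm\lambda|\le M$. For
$\zeta\in\cG$ define
\[
(J\zeta)(\lambda)=\hat\zeta(\lambda+\tfrac i2e_1),\qquad
m^\sharp(\lambda)=n\,m_n(\lambda)\prod_{l>1}
\frac{\coth\pi(\lambda_1-\lambda_l)}{\lambda_1-\lambda_l}\ \ge0 .
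\]
We call $h$ \emph{regular} if it is entire and bounded in every horizontal strip.

\begin{lemma}\label{form}
The map $J$ extends to the domain of $X^{1/2}$, with
$\|J\zeta\|_{L^2(m^\sharp)}=\|X^{1/2}\zeta\|$. For regular $h$, the operator
$F_n(h)$ preserves this domain, and
\begin{equation}\label{JF}
JF_n(h)\zeta=\Big(h(\lambda_1+\tfrac i2)+\sum_{l>1}h(\lambda_l)\Big)J\zeta .
\end{equation}
Consequently, in the chain of $N\ge n$ particles,
\begin{equation}\label{energy}
\|H^{1/2}F_n(h)\zeta\|\le n\sup_{|\Imm\lambda|\le1/2}|h|\ \|H^{1/2}\zeta\| .
\end{equation}
\end{lemma}

\begin{proof}
Let $\zeta\in\cG$. Insert eq.(\ref{dual}) in
$\zeta=\int w_\lambda\hat\zeta\,m_n\,d\lambda$ and shift $\lambda_j$ by $i$ in the
$j$-th term. The zeros of $m_n$ cancel the denominators, and we obtain
\[
\widehat{X\zeta}(\lambda)=\sum_j\prod_{l\ne j}\frac{i}{\lambda_j-\lambda_l}\;
\hat\zeta(\lambda+ie_j).
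\]
The poles cancel by symmetry, so $X\zeta\in\cG$. In $\langle\zeta,X\zeta\rangle$
the $n$ terms are equal. Shift $\lambda_1$ by $-i/2$ in the first one. Since
$i\sinh\pi(x-i/2)=\cosh\pi x$, this gives
$\langle\zeta,X\zeta\rangle=\|J\zeta\|^2$.

If $\zeta\in C_c^\infty$, then $\hat\zeta$ is entire and bounded in tubes, so
$e^{-\epsilon H_{[1,n]}}\zeta\in\cG$. The kernel of this semigroup is dominated by
the free heat kernel. Hence $Xe^{-\epsilon H_{[1,n]}}\zeta$ stays bounded in $L^2$
as $\epsilon\to0$, and $e^{-\epsilon H_{[1,n]}}\zeta\to\zeta$ in the graph norm of
$X^{1/2}$. So $\cG$ is a core for $X^{1/2}$. Eq.(\ref{JF}) is clear on $\cG$ and
extends by continuity.

Finally, for $n<N$ we have $H=H_{[1,n]}+H_{[n+1,N]}+e^{-q_{n+1}}X$. The operator
$F_n(h)$ commutes with the first two terms and with $q_{n+1}$, which gives
eq.(\ref{energy}). The case $n=N$ is trivial.
\end{proof}

\subsection{Interlacing.}

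Let $\theta(\lambda)=\frac12(1+\tanh\pi\lambda)$,
$\theta_a=\theta(\cdot-a)$ and $k=\theta'=\frac\pi2\cosh^{-2}\pi\lambda$. If $G$
is bounded and holomorphic near the strip $|\Imm s|\le\frac12$, integrating
$G(z)/\sinh^2\pi(z-s)$ around the strip gives
\begin{equation}\label{strip}
G'=k*g,\qquad g(s)=-i\big(G(s+\tfrac i2)-G(s-\tfrac i2)\big).
\end{equation}

The eigenvalues of a classical Lax matrix interlace those of its corner. The
quantum statement holds once the step function is smoothed to $\theta$.

\begin{proposition}\label{inter}
For every real $a$, one has $0\le F_n(\theta_a)-F_{n-1}(\theta_a)\le1$.
\end{proposition}

\begin{proof}
Let $h=\theta*\gamma$, where $\gamma$ is a Gaussian probability density. Then $h$
is regular and $2\Imm h(\lambda+\frac i2)=\gamma(\lambda)\ge0$ for real $\lambda$.
For a unit vector $\zeta$ of compact support, the function
\[
G(s)=\langle X^{i\bar s}\zeta,F_n(h)X^{is}\zeta\rangle
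\]
is entire and bounded in horizontal strips. For real $s$ put
$\zeta_s=X^{is-1/2}\zeta$. Then
$G(s+\frac i2)=\langle X\zeta_s,F_n(h)\zeta_s\rangle$, and $G(s-\frac i2)$ is its
complex conjugate. By Lemma \ref{form},
\[
g(s)=\int\gamma(\lambda_1)\,|J\zeta_s|^2\,m^\sharp\,d\lambda\ \ge0 .
\]
So $G$ is nondecreasing on $\R$, by eq.(\ref{strip}).

Conjugation by $X^{is}$ replaces $p_n$ by $p_n+s$, hence $A_{[1,n]}(u)$ by
$A_{[1,n]}(u)-sA_{[1,n-1]}(u)$. Divide by $-s$ and let $s\to\pm\infty$. The
coefficients converge to those of $A_{[1,n-1]}(u)$ on the core $C_c^\infty$, hence
in the strong resolvent sense. As they commute, their joint spectral measure in
the state $\zeta$ converges weakly. Under this convergence of polynomials, $n-1$
roots tend to those of the limit and the last one tends to $\pm\infty$. Therefore
\[
G(\pm\infty)=\langle\zeta,F_{n-1}(h)\zeta\rangle+h(\pm\infty).
\]
Now use $G(-\infty)\le G(0)\le G(+\infty)$, and let $\gamma$ shrink to the point
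$a$.
\end{proof}

If $h=c+\theta*g$ with $c\in\mathbb C$ and $g\in L^1$, set
$\|h\|_*=|c|+\|g\|_{L^1}$. Proposition \ref{inter} gives a bound independent of
$n$:
\begin{equation}\label{Delta}
\Delta_n(h):=F_n(h)-F_{n-1}(h),\qquad \|\Delta_n(h)\|\le\|h\|_* .
\end{equation}
By eq.(\ref{strip}), a function $h$ bounded and holomorphic near the strip
satisfies
\[
\|h\|_*\le|h(-\infty)|+\sup_{|s|\le1/2}\|h'(\cdot+is)\|_{L^1}.
\]
Every continuous $h$ with finite limits at $\pm\infty$ is a uniform limit of
functions of finite $*$-norm, and $\|F_n(h)\|\le n\sup|h|$. For such $h$,
therefore,
\begin{equation}\label{slow}
\lim_{\epsilon\to0}\ \limsup_{N\to\infty}\ \max_{|n-n'|\le\epsilon N}
\frac{\|F_n(h)-F_{n'}(h)\|}{N}=0 .
\end{equation}

\section{Cutting the chain.}

We need two further operator inequalities. The first compares a chain with its
pieces. The second is a quantum form of the positivity of the Lyapunov exponent
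in the Thouless formula. Let $\ell_u(\lambda)=\log|u-\lambda|$, and write
$\langle\cdot\rangle$ for the expectation in a unit vector of finite energy.

\begin{proposition}\label{cut}
For $a\le c\le b$ and $\Imm u\ge\frac12$,
\begin{equation}\label{pinch}
\langle F_{[a,b]}(\ell_u)\rangle\ge
\langle F_{[a,c-1]}(\ell_u)\rangle+\langle F_{[c+1,b]}(\ell_u)\rangle+\log\Imm u .
\end{equation}
If $\langle|q_a-q_b|\rangle$ is finite, then for every real $\lambda$,
\begin{equation}\label{thouless}
\big\langle q_b-q_a+F_{[a,b]}\big(\varphi(\lambda-\cdot)\big)\big\rangle\ge-\log4 .
\end{equation}
\end{proposition}

\begin{proof}
We omit the argument $u$. For $\zeta\in C_c^\infty$ and $I=[a,b]$ put
\[
S^+_I(\zeta)=\Imm\langle A_{[a,b-1]}\zeta,e^{q_b}A_I\zeta\rangle,\qquad
S^-_I(\zeta)=\Imm\langle A_{[a+1,b]}\zeta,e^{-q_a}A_I\zeta\rangle ,
\]
and $S^\pm_\emptyset=0$. Expand $A_I$ at its last or first site, and use
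$\Imm\langle\zeta,e^{\pm q}p\,\zeta\rangle=\pm\frac12\|e^{\pm q/2}\zeta\|^2$. By
induction on the length,
\begin{align*}
S^+_I(\zeta)&=(\Imm u-\tfrac12)\sum_{j\in I}\|e^{q_j/2}A_{[a,j-1]}\zeta\|^2,\\
S^-_I(\zeta)&=(\Imm u+\tfrac12)\sum_{j\in I}\|e^{-q_j/2}A_{[j+1,b]}\zeta\|^2 .
\end{align*}
Both are nonnegative. Now expand $A_I$ at the site $c$. With $L=[a,c-1]$ and
$R=[c+1,b]$ this gives
\[
\Imm\langle A_LA_R\zeta,A_I\zeta\rangle=\Imm u\,\|A_LA_R\zeta\|^2
+S^+_L(e^{-q_c/2}A_R\zeta)+S^-_R(e^{q_c/2}A_L\zeta).
\]
By the Cauchy--Schwarz inequality,
\begin{equation}\label{norm1}
\|A_I\zeta\|\ge\Imm u\,\|A_LA_R\zeta\| .
\end{equation}

Next take $\Imm u=\frac12$ and write $A'=A_{[a+1,b]}$. We have
$e^{-q_a/2}A_Ie^{q_a/2}=A_I+\frac i2A'$, and eq.(\ref{norm1}) with $c=a$ gives
$\|A'\zeta\|\le2\|A_I\zeta\|$. Keeping only the term $j=b$ in $S_I^-$, we get
\begin{equation}\label{norm2}
\|e^{(q_a-q_b)/2}\zeta\|^2\le S_I^-(e^{q_a/2}\zeta)
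=\Imm\langle A'\zeta,A_I\zeta\rangle+\tfrac12\|A'\zeta\|^2\le4\|A_I\zeta\|^2 .
\end{equation}

Since $C_c^\infty$ is a core for $A_I$, eqs.(\ref{norm1}) and (\ref{norm2}) are
inequalities between positive self-adjoint operators. The logarithm is operator
monotone. Thus eq.(\ref{norm1}) gives eq.(\ref{pinch}), and eq.(\ref{norm2}) gives
eq.(\ref{thouless}) with $\log(\lambda^2+\frac14)$ in place of $\varphi(\lambda)$.
It remains to average over $\lambda$, using $\int k=1$ and
\[
\varphi=k*\log(\lambda^2+\tfrac14).
\]
To check this identity, note that
$\log(1+4\lambda^2)=2\int_0^\infty(1-\cos\kappa\lambda)e^{-\kappa/2}d\kappa/\kappa$
and that $k$ has Fourier transform $\kappa/(2\sinh\frac\kappa2)$. By
eq.(\ref{phi}) the two sides differ by a constant. Both are
$2\log|\lambda|+o(1)$ at infinity.
\end{proof}

\section{Fractional powers of the dual operator.}

Let $\eta\ne0$ be real, and let $f(\lambda)=e^{-\lambda^2+i\kappa\lambda}$ with
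$\kappa$ real. Define $D_0=0$ and $D_n=D_n(f,\eta)$ by
\begin{equation}\label{D}
\widehat{D_n\zeta}(\lambda)=\sum_{l=1}^nf(\lambda_l)\prod_{k\ne l}
\frac{\Gamma(i(\lambda_l-\lambda_k))}{\Gamma(i(\lambda_l-\lambda_k-\eta))}\;
\hat\zeta(\lambda-\eta e_l).
\end{equation}
Formally, $f=1$ and $\eta=i$ give the mirror image of eq.(\ref{dual}), that is,
multiplication by $e^{-q_1}$. For real $\eta$ the product in the $l$-th term has
squared modulus $m_n(\lambda-\eta e_l)/m_n(\lambda)$. So each term is
$f(\lambda_l)$ times a unitary operator of $L^2(\R^n,m_n)$. It follows that
\begin{equation}\label{Dbound}
\|D_n\|\le n,\qquad
\|H^{1/2}D_N\zeta\|\le N\big(\|H^{1/2}\zeta\|+|\eta|\,\|\zeta\|\big).
\end{equation}
Since $H$ is multiplication by $\frac12\sum\lambda_l^2$, the evolution of $D_N$ is
free:
\begin{equation}\label{free}
e^{i\tau H}D_N(f,\eta)e^{-i\tau H}=e^{-i\tau\eta^2/2}\,D_N(e^{i\tau\eta\lambda}f,\eta).
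\end{equation}

We now compute the change in $D_n$ when a particle is added. Put
\[
r(x)=\frac{\Gamma(i(x+\eta))}{\Gamma(ix)},\qquad
E_n(z)=\prod_{l=1}^nr(z-\lambda_l-\eta),\qquad
E'_n(z)=\prod_{l=1}^nr(\lambda_l-z),
\]
the last two being functions of the rapidities of $[1,n]$. The symbol $\oint$
denotes the integral over $\Imm z=-\frac34$ minus the integral over
$\Imm z=\frac34$, both taken from left to right. On these lines $E_n$ and $E_n'$
are bounded operators, uniformly in $z$.

\begin{proposition}\label{rec}
For every $n\ge1$,
\begin{equation}\label{step}
D_n-D_{n-1}=\frac{\Gamma(-i\eta)}{2\pi}\oint f(z)\,E_n(z)\,E'_{n-1}(z)\,dz\;
e^{i\eta q_n}.
\end{equation}
\end{proposition}

\subsection{The case $n=1$.}

Here $D_1=f(p)e^{i\eta q}$ and $E_1(z)=\Gamma(i(z-p))/\Gamma(i(z-p-\eta))$. The
only pole between the two lines is $z=p$, with residue $1/(i\Gamma(-i\eta))$.
This gives eq.(\ref{step}).

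\subsection{General case.}

We first express eq.(\ref{MB}) as a formula for transforms. Let $v$ be a symmetric
function of $\mu\in\R^{n-1}$. Assume that, for every $M$, the map
$s\mapsto v(\mu_1+s,\dots,\mu_{n-1}+s)$ is holomorphic near
$|\Imm s|\le\frac18$, with values in $L^2(e^{M|\mu|}m_{n-1})$. Let $\zeta'$ have
transform $v$, and let $\chi\in C_c^\infty(\R)$. Then the transform of
$\zeta'\otimes\chi$ is, for real $\lambda$,
\begin{equation}\label{K}
\begin{gathered}
\int dq\,\chi(q)\int_{\Imm\mu_j=-1/8}K(\lambda,\mu,q)\,v(\mu)\,m_{n-1}(\mu)\,d\mu,\\
K(\lambda,\mu,q)=e^{-iq(\sum\lambda_l-\sum\mu_j)}\prod_{j,l}\Gamma(i(\mu_j-\lambda_l)).
\end{gathered}
\end{equation}
To see this, take $\Imm\lambda_l=-\frac18$ and real $\mu$ in eq.(\ref{MB}). By
Stirling's formula, the factor multiplying $w_\mu m_{n-1}$ lies in $L^2(m_{n-1})$,
with norm $O(e^{C|\lambda|})$ locally uniformly in $q_n$. It is therefore the
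transform of $w_\lambda(\cdot,q_n)$. Write any $\zeta\in\cG$ as
$\int_{\Imm\lambda_l=-1/8}w_\lambda\hat\zeta\,m_n\,d\lambda$, and compute
$\langle\zeta,\zeta'\otimes\chi\rangle$ by Parseval's formula in the first $n-1$
variables. After complex conjugation the $\lambda_l$ lie on
$\Imm\lambda_l=\frac18$. Lowering all the $\lambda_l$ and $\mu_j$ together by
$i/8$ gives eq.(\ref{K}).

The class of such $v$ is dense. It is preserved by $D_{n-1}$, and by
$E'_{n-1}(z)$ for $\Imm z=\pm\frac34$, because the poles of $r(\mu-z)$ are at
distance at least $\frac14$ from the real axis.

The rest is a residue computation of the kind used for kernel functions of
Ruijsenaars operators \cite{KNS}. Let the $\lambda_l$ be real and distinct, and
let the $\mu_j$ be distinct with $\Imm\mu_j=-\frac18$. The poles of
$\prod_lr(z-\lambda_l-\eta)\prod_jr(\mu_j-z)$ between the two lines are
$z=\lambda_l$ and $z=\mu_j+\eta$. Hence
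\begin{align*}
\frac{\Gamma(-i\eta)}{2\pi}\oint f(z)&\prod_lr(z-\lambda_l-\eta)\prod_jr(\mu_j-z)\,dz\\
&=\sum_lf(\lambda_l)\prod_{k\ne l}r(\lambda_l-\lambda_k-\eta)\prod_jr(\mu_j-\lambda_l)\\
&\quad-\sum_jf(\mu_j+\eta)\prod_{k\ne j}r(\mu_k-\mu_j-\eta)\prod_lr(\mu_j-\lambda_l).
\end{align*}
Multiply by $e^{i\eta q}K\,v\,m_{n-1}\chi$ and integrate as in eq.(\ref{K}). All
terms converge absolutely, since $m_{n-1}$ cancels the poles at $\mu_j=\mu_k$. The
left side gives the right side of eq.(\ref{step}) applied to $\zeta'\otimes\chi$.
For the two sums we use
\begin{align*}
e^{i\eta q}K\prod_jr(\mu_j-\lambda_l)&=K(\lambda-\eta e_l,\mu,q),\\
e^{i\eta q}K\prod_lr(\mu_j-\lambda_l)&=K(\lambda,\mu+\eta e_j,q).
\end{align*}
The first sum thus gives $D_n(\zeta'\otimes\chi)$. In the second, replace $\mu_j$
by $\mu_j-\eta$ and note that
\[
m_{n-1}(\mu-\eta e_j)\prod_{k\ne j}r(\mu_k-\mu_j)
=m_{n-1}(\mu)\prod_{k\ne j}r(\mu_j-\mu_k-\eta).
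\]
It gives $(D_{n-1}\zeta')\otimes\chi$. Both sides of eq.(\ref{step}) are bounded
operators, so Proposition \ref{rec} follows. \qed

\section{The hydrodynamic limit.}

In the first two subsections $\Omega=(\Omega_N)$ is any sequence of unit vectors
satisfying eq.(\ref{bounds}). We do not assume that it has a profile.

Fix a free ultrafilter on the integers, and take all limits in $N$ along it.
Bounded sequences $\zeta=(\zeta_N)$, modulo null sequences, form a Hilbert space
with scalar product $\lim\langle\zeta_N,\zeta'_N\rangle$. Every uniformly bounded
sequence of operators acts on it. Let $\cE$ be the subspace of sequences with
$\|H^{1/2}\zeta_N\|=O(\sqrt N)$, and let $\cK$ be its closure.

We record two estimates. First, $(\sum|\lambda_j|)^2\le2NH_I$ and $H_I\le H$, so
\begin{equation}\label{tail}
|h(\lambda)|\le\delta|\lambda|\quad\Longrightarrow\quad
\|F_I(h)\zeta_N\|\le C_\zeta\,\delta N\qquad(\zeta\in\cE).
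\end{equation}
On $\cE$, any continuous $h=o(|\lambda|)$ can therefore be approximated by
compactly supported functions, and then by regular ones, uniformly in $I$.

Second, $q_j-q_{j+1}\le V_j$, so $q_n+V_1+\dots+V_{n-1}$ increases with $n$. For
$\delta N\le n\le(1-\delta)N$ this gives
$|q_n|\le(\delta N)^{-1}\sum_j|q_j|+\sum_jV_j$. By eq.(\ref{bounds}), in the state
$\Omega_N$ and over this range of $n$,
\begin{equation}\label{bv}
\max_n\langle|q_n|\rangle+\sum_n\langle|q_{n+1}-q_n|\rangle\le C_\delta N .
\end{equation}

\subsection{Macroscopic observables commute.}

\begin{lemma}\label{add}
Remove $o(N)$ sites from $[1,n]$, where $n=n(N)\le N$, and let $B$ run over the
remaining intervals. For $\zeta,\zeta'\in\cE$ and continuous $h=o(|\lambda|)$,
\[
\lim\frac1N\Big\langle\zeta'_N,\Big(F_n(h)-\sum_BF_B(h)\Big)\zeta_N\Big\rangle=0 .
\]
\end{lemma}

\begin{proof}
By polarization we may take $\zeta'=\zeta$. Since $H_{[1,n]}\le H$ and
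$\sum_BH_B\le H$, the limit is $\int h\,d\tau$, where $\tau$ is a signed measure
of mass zero with $\int\lambda^2d|\tau|<\infty$. By repeated use of
eq.(\ref{pinch}), the harmonic function $P(u)=\int\ell_u\,d\tau$ is nonnegative
for $\Imm u>\frac12$. Also
\[
P(iy)=\frac12\int\log(1+\lambda^2/y^2)\,d\tau=O(y^{-2}).
\]
By Harnack's inequality, a positive harmonic function in a half-plane is at least
$c/y$ on the imaginary axis for large $y$. So $P=0$, first for $\Imm u>\frac12$
and then for $\Imm u>0$. The vertical derivative of $P$ is $\pi$ times the Poisson
integral of $\tau$. Hence $\tau=0$.
\end{proof}

Choose a countable dense set $\cX\subset(0,1)$.

\begin{proposition}\label{random}
The operators $F_{\lfloor xN\rfloor}(h)/N$ and $\beta(q_{\lfloor xN\rfloor}/N)$,
for $x\in\cX$ and $h,\beta\in C_0(\R)$, preserve $\cK$ and commute on it. There is
a random profile $(Q,\rho)$ with the following property. The cyclic subspace of
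$\Omega$ is the $L^2$ space of the underlying probability, $\Omega$ is the
constant $1$, and these operators multiply by $\cN(x;h)$ and $\beta(Q(x))$.
\end{proposition}

\begin{proof}
By uniform approximation we may assume that $h$ is regular and
$\beta\in C_c^\infty$. The operators then preserve $\cE$, by eq.(\ref{energy}) and
the Leibniz rule.

Let $n'=\lfloor x'N\rfloor\le n=\lfloor xN\rfloor$. By Lemma \ref{add}, between
vectors of $\cE$ we may replace $F_n(h)/N$ by
$(F_{n'-1}(h)+F_{[n'+1,n]}(h))/N$. This operator commutes with $q_{n'}$ and with
$F_{n'-1}(h')$. By eq.(\ref{slow}), $F_{n'-1}(h')/N$ and $F_{n'}(h')/N$ have the
same limit. Positions with label greater than $n$ commute with $F_n(h)$ exactly.
This proves commutativity.

The spectral theorem now gives random measures $\cN(x)$ and random variables
$Q(x)$ for $x\in\cX$. By eq.(\ref{bv}), $Q(x)$ is almost surely finite. By the
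energy bound, $\cN(x)$ has mass $x$, and its second moment has bounded
expectation. The measure $\cN(x)-\cN(x')$ is positive, because it represents
$F_{[n'+1,n]}/N$. So the $\cN(x)$ define a measure $\rho$. By eq.(\ref{tail}) the
identification of $F_n(h)/N$ with $\cN(x;h)$ extends to continuous
$h=o(|\lambda|)$.

Apply eq.(\ref{thouless}) on the interval $[n',n]$ to the vectors
$\beta(q_{n'}/N)\beta(q_n/N)T\Omega$, where $T$ is a polynomial in the generators
above. Divide by $N$ and use Lemma \ref{add}. We find that
\[
\big|\beta(Q(x'))\beta(Q(x))T\big|^2\,\big(Y(x,\lambda)-Y(x',\lambda)\big)
\]
has nonnegative expectation. Such $T$ are dense and $\beta$ is arbitrary, so
$Y(x,\lambda)\ge Y(x',\lambda)$ almost surely. Almost surely this holds for all
$x'<x$ in $\cX$ and all rational $\lambda$, hence for all real $\lambda$. The
integral in eq.(\ref{Y}) is continuous in $x$, so $Q$ extends to $(0,1)$ by limits
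from the right.
\end{proof}

\subsection{The limit of $D_N$.}

\begin{proposition}\label{static}
Let $\sigma$ be the free density of the random profile. For real $\xi\ne0$ one
has, in $\cK$,
\[
\frac1ND_N(f,\xi/N)\,\Omega=\Big(\int f(\lambda)e^{i\xi y}\,\sigma(dy,d\lambda)\Big)\Omega .
\]
\end{proposition}

\begin{proof}
Both sides lie in $\cK$, by eq.(\ref{Dbound}). It is enough to pair them with an
arbitrary $\zeta\in\cE$. Put $\eta=\xi/N$.

\emph{Step 1: the three increments.} Define
\[
a_z(\lambda)=\psi(i(z-\lambda))-\tfrac12\varphi(\lambda),\qquad
b_z(\lambda)=\psi(i(\lambda-z))-\tfrac12\varphi(\lambda),
\]
and let $\tilde a_z,\tilde b_z$ be the averages of $a_{z-s\eta},b_{z-s\eta}$ over
$0\le s\le1$. Then
\begin{gather*}
E_n(z)E'_{n-1}(z)=e^{i\eta F_n(\varphi/2)}\,G_{n,n-1}(z)\,e^{i\eta F_{n-1}(\varphi/2)},\\
G_{n,n'}(z)=e^{i\eta F_n(\tilde a_z)}e^{i\eta F_{n'}(\tilde b_z)} .
\end{gather*}
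We use the following consequences of $\psi(w)=\log w+O(1/w)$ and
$\psi'(w)=1/w+O(1/w^2)$.

For $\Imm z=\pm\frac34$, the functions $a_z,b_z$ are continuous on $\R$ and have
finite limits at $\pm\infty$. Their imaginary parts are bounded uniformly in $z$.
The same holds throughout $|\Imm z|\le\frac34$ for
\[
a_z(\lambda)+b_z(\lambda)=\varphi(z-\lambda)-\varphi(\lambda),
\]
which is holomorphic in $z$ for $|\Imm z|<1$. As $|\eta|n\le|\xi|$, all the
exponentials are bounded uniformly in $n$, $N$ and $z$. Finally, the three
functions
\[
a_z\ \ (\Imm z=-\tfrac34),\qquad b_z\ \ (\Imm z=\tfrac34),\qquad
a_z+b_z\ \ (\Imm z=0)
\]
have no singularity in $|\Imm\lambda|<\frac34$. They and their $z$-derivatives
have $*$-norm $O(1+|z|)$.

The operators $G_{n,n}(z)$ and $G_{n-1,n-1}(z)$ are holomorphic between the two
lines. By Cauchy's theorem,
\begin{align}
\oint fG_{n,n-1}\,dz&=\int_{\Imm z=-3/4}f\,(G_{n,n-1}-G_{n-1,n-1})\,dz\nonumber\\
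&\quad+\int_{\Imm z=3/4}f\,(G_{n,n}-G_{n,n-1})\,dz\label{three}\\
&\quad-\int_{\R}f\,(G_{n,n}-G_{n-1,n-1})\,dz .\nonumber
\end{align}
To each difference we apply Duhamel's formula,
\[
e^{i\eta F_n(h)}-e^{i\eta F_{n-1}(h)}
=i\eta\int_0^1e^{is\eta F_n(h)}\Delta_n(h)\,e^{i(1-s)\eta F_{n-1}(h)}ds,
\]
with $h=\tilde a_z$, $\tilde b_z$ and $\tilde a_z+\tilde b_z$ respectively. The
contours have been chosen so that eq.(\ref{Delta}) applies in all three cases.
Note that $i\eta\,\Gamma(-i\eta)\to-1$.

Summing eq.(\ref{step}) over $n$, we obtain $\langle\zeta,D_N\Omega\rangle/N$ as
three integrals, over $z$ and $s$, of $f(z)$ times expressions
\begin{equation}\label{riemann}
\frac1N\sum_{n=1}^N\langle\zeta_N,L_n\,\Delta_n(h)\,R_n\,\Omega_N\rangle .
\end{equation}
Here $L_n$ and $R_n$ are products of the exponentials above. The leftmost factor
of $L_n$ is $e^{i\eta F_n(\varphi/2)}$, and $R_n$ ends with
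$e^{i\eta F_{n-1}(\varphi/2)}e^{i\eta q_n}$. The expressions (\ref{riemann}) are
$O(1+|z|)$ and locally Lipschitz in $(z,s)$, uniformly in $N$. As $f$ has Gaussian
decay, we may take the limit at fixed $(z,s)$. We may also drop the tildes, at a
cost $O(1/N)$.

\emph{Step 2: Riemann sums.} Partition $(0,1)$ by points of $\cX$, with mesh
$\epsilon$. Discard the first and last blocks of labels, at a cost $O(\epsilon)$.
In every other block, replace $L_n,R_n$ by their values at the left end $n_0$.
Since $\|\Delta_n(h)\|\le\|h\|_*$, the error tends to zero with $\epsilon$, for the
following three reasons.

The factors containing $a_z$ or $b_z$ vary slowly in norm, by eq.(\ref{slow}). The
two factors containing $\varphi/2$ act on $\zeta_N$ and on
$e^{i\eta q_{n_0}}\Omega_N$, which have energy $O(N)$. They vary slowly on these
vectors, by eqs.(\ref{tail}) and (\ref{slow}). Lastly,
$|e^{i\alpha}-1|^2\le2|\alpha|$ and eq.(\ref{bv}) give, for $\epsilon<\delta$,
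\[
\frac1N\sum_n\big\|(e^{i\eta q_n}-e^{i\eta q_{n_0}})\Omega_N\big\|^2
\le C'_\delta\,\epsilon+C\delta .
\]

After the replacement, the sum of the $\Delta_n(h)$ over each block telescopes.
By Proposition \ref{random}, and the approximations (\ref{tail}) and (\ref{bv}),
all the remaining operators act in the limit by multiplication. The product of
$L_{n_0}$ and $R_{n_0}$ becomes $e^{i\xi Y(x,z)}$, where $Y$ is continued to complex
$z$ by eq.(\ref{Y}). We are left with a Riemann--Stieltjes sum. Since $Q$ is
continuous off a countable set, this sum converges almost surely and boundedly as
$\epsilon\to0$. Thus the limit of (\ref{riemann}) is
\[
\Big\langle\zeta,\Big(\int e^{i\xi Y(x,z)}h(\lambda)\,\rho(dx,d\lambda)\Big)\Omega\Big\rangle .
\]

\emph{Step 3: the residue.} Put $g(z)=f(z)e^{i\xi Y(x,z)}$. By eq.(\ref{three}),
$D_N\Omega/N$ is the integral against $\rho(dx,d\lambda)$ of
\[
-\frac1{2\pi}\Big[\int_{\Imm z=-3/4}g\,a_z(\lambda)\,dz
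+\int_{\Imm z=3/4}g\,b_z(\lambda)\,dz
-\int_\R g\,(a_z+b_z)(\lambda)\,dz\Big].
\]
By $\psi(w)=\psi(1+w)-1/w$, the functions $a_z+1/(i(z-\lambda))$ and
$b_z-1/(i(z-\lambda))$ are holomorphic in $|\Imm z|<1$. Their contributions cancel
the third integral. What remains is
\[
\frac1{2\pi i}\oint\frac{g(z)}{z-\lambda}\,dz=f(\lambda)e^{i\xi Y(x,\lambda)},
\]
as claimed.
\end{proof}

\subsection{Proof of Theorem \ref{main}.}

We first show that a profile is determined by its free density $\sigma$, provided
$\int|y|\,d\sigma<\infty$. This condition is equivalent to $Q\in L^1$. Let
\[
\cI(\omega)=\int y\,d\omega-\frac12\iint\varphi(\lambda-\mu)\,d\omega\,d\omega ,
\]
and let $\omega_x\le\sigma$ be the image of the restriction of $\rho$ to
$(0,x]\times\R$. Its $\lambda$-marginal is $\cN(x)$. By eq.(\ref{Y}) and the
symmetry of $\varphi$, we have $\cI(\omega_x)=\int_0^xQ$.

Let $0\le\omega\le\sigma$ have mass $x$, and let $\hat\delta$ be the Fourier
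transform of the $\lambda$-marginal of $\omega-\omega_x$. Since this marginal has
mass zero, eq.(\ref{phi}) gives
\begin{equation}\label{convex}
\cI(\omega)-\cI(\omega_x)=\int\big(y-Y(x,\lambda)\big)\,d(\omega-\omega_x)
+\int_0^\infty\frac{|\hat\delta(\kappa)|^2}{e^\kappa-1}\,d\kappa .
\end{equation}
Because $Y$ is monotone, $\omega_x$ coincides with $\sigma$ on $\{y<Y(x,\lambda)\}$
and vanishes on $\{y>Y(x,\lambda)\}$. So the first term is nonnegative. Thus
$\omega_x$ is a minimizer of $\cI$, and every minimizer has marginal $\cN(x)$. This
determines $\rho$ and $Q$ from $\sigma$.

Now let $\Omega_N$ be as in the theorem. By eq.(\ref{bounds}) and Fatou's lemma,
$Q_0\in L^2$. Hence $|y|$ is integrable for $\sigma_0$, and so for $\sigma_t$.
Choose $\cX$ among the continuity points of $Q_0$. The random profile of $\Omega$
is then the given one, and Proposition \ref{static} says that
\[
\lim\Big\|\Big(\frac1ND_N(f,\xi/N)-\int fe^{i\xi y}d\sigma_0\Big)\Omega_N\Big\|=0 .
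\]
Let $\Omega_N(t)=e^{-iNtH}\Omega_N$. The function $e^{it\xi\lambda}f$ is again of
the allowed form, so eq.(\ref{free}) with $\tau=Nt$ gives
\begin{equation}\label{timet}
\lim\Big\|\Big(\frac1ND_N(f,\xi/N)-\int fe^{i\xi y}d\sigma_t\Big)\Omega_N(t)\Big\|=0 .
\end{equation}

The states $\Omega_N(t)$ also satisfy eq.(\ref{bounds}), with a constant depending
on $t$. Indeed, the energy is conserved, and $\dot q_j=p_j$ shows that
$(\sum_j\|q_j\Omega_N(t)\|^2)^{1/2}$ grows by at most $N|t|\sqrt{2CN}$. So they have
a random profile, for any choice of $\cX$.

Compare Proposition \ref{static} with eq.(\ref{timet}), for
$f=e^{-\lambda^2+i\kappa\lambda}$ and rational $\kappa,\xi$. By uniqueness of the
Fourier transform, the free density of this random profile is almost surely
$\sigma_t$. By the first part of the proof, the profile is deterministic and is
given by eq.(\ref{var}). In particular it depends neither on $\cX$ nor on the
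ultrafilter.

We may include in $\cX$ any given continuity point of $Q_t$. Then
eq.(\ref{conv}) holds at that point along every free ultrafilter, hence as an
ordinary limit. \qed

\begin{corollary}\label{charges}
Suppose in addition that $\langle F_N(|\lambda|^d)\rangle=O(N)$ in the initial
state, for some $d\ge1$. Then at time $Nt$,
$F_{\lfloor xN\rfloor}(h)/N\to\cN_t(x;h)$ in probability for every $x\in(0,1)$ and
every continuous $h=o(|\lambda|^d)$.
\end{corollary}

\begin{proof}
By eq.(\ref{slow}), the convergence for compactly supported $h$ extends from the
continuity points of $Q_t$ to all $x$. By Proposition \ref{inter},
$F_n(\theta_a)$ and $F_n(1-\theta_{-a})$ increase with $n$. So $F_n(h_d)\le F_N(h_d)$
for
\[
h_d=\int_0^\infty a^{d-1}(\theta_a+1-\theta_{-a})\,da,
\]
a function comparable to $1+|\lambda|^d$. Since $F_N(h_d)$ is conserved, the tails
of $h$ are uniformly negligible in mean.
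\end{proof}

For $d>2$ this covers the profiles of momentum and energy. For larger $d$ it
covers the higher conserved charges.

\section{Conclusion.}

The minimum in eq.(\ref{var}) selects a fraction $x$ of the particles. It is a
macroscopic counterpart of the sums over subsets in the higher dual equations of
\cite{Ba2}, although only the first of these equations was needed.

The proof gives no rate of convergence. It also uses the free ends, through
eq.(\ref{free}), so it does not cover the closed chain or a chain in an external
potential. Propositions \ref{random} and \ref{static} do not refer to the
dynamics, and apply to those systems as well. What is missing there is the
macroscopic limit of the commutator of $D_N$ with the additional potential.

\section{Appendix.}

\begin{proof}[Proof of Theorem \ref{pde}]
Let $M(y,\lambda)=\int_{-\infty}^ys(y',\lambda)\,dy'$. The measure $\sigma_t$ gives
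no mass to graphs. So for each $(x,t)$ the description of $\omega_x$ above gives
\begin{equation}\label{fixed}
\cN(\lambda)=M\big(Y(\lambda)-t\lambda,\lambda\big),\qquad Y=Q+\varphi*\cN,\qquad
\int\cN\,d\lambda=x .
\end{equation}
We regard these as equations for $(Y,Q)\in\mathcal B\times\R$. Here $\mathcal B$ is
the space of continuous functions with norm $\sup|Y|/(1+|\lambda|)$.

By dominated convergence, $(Y,t)\mapsto\cN$ is a $C^1$ map into
$L^1((1+|\lambda|)d\lambda)$. Convolution with $\varphi$ maps this space compactly
into $\mathcal B$, because $\varphi$ is Lipschitz and grows logarithmically. Write
$s$ for $s(Y-t\lambda,\lambda)$. The linearized map
\[
(\delta Y,\delta Q)\mapsto
\Big(\delta Y-\delta Q-\varphi*(s\,\delta Y),\ \int s\,\delta Y\Big)
\]
is then a compact perturbation of the identity. On its kernel, eq.(\ref{phi})
gives
\[
\int s\,\delta Y^2=\int s\,\delta Y\ \varphi*(s\,\delta Y)\le0 .
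\]
So $s\,\delta Y=0$ and $\delta Y=\delta Q$, and $\int s>0$ forces $\delta Q=0$. The
linearized map is therefore invertible. The implicit function theorem provides a
$C^1$ branch of solutions of eq.(\ref{fixed}).

This branch is the profile. Indeed, by the computation (\ref{convex}), the
restriction of $\sigma_t$ to $\{y\le Y(\lambda)\}$ is a minimizer, so the two have
the same $\cN$. They then have the same $Q$, because
$\int M(Q+\varphi*\cN-t\lambda,\lambda)\,d\lambda$ is nondecreasing in $Q$, with
positive derivative on the branch.

Differentiating eq.(\ref{fixed}), we get
\[
\rho=s\,(\nu+\varphi*\rho),\qquad j=s\,(\lambda-\bar v+\varphi*j).
\]
Eliminating $s$ gives the last of eqs.(\ref{ghd}). Integrate it over $\lambda$,
using $\int\rho=1$, $\int j=0$ and the symmetry of $\varphi$. This gives
$\bar v=\int\lambda\rho$. The two conservation laws express the equality of mixed
derivatives, in the sense of distributions.
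\end{proof}

\begin{proof}[Proof of Proposition \ref{product}]
The bounds (\ref{bounds}) are immediate, and so is the convergence of
$q_{\lfloor xN\rfloor}/N$ to $Q(x)=\int_0^x\nu$.

Freeze $\chi$ and $\nu$ at their values at $x$. Let $\alpha_l(x;h)$ be the
expectation of $F_{[1,l-1]}(h)$ in the resulting homogeneous state. By
eq.(\ref{pinch}), $\alpha_l(x;\ell_u)$ is superadditive in $l$ when $\Imm u\ge1$. By
the energy bound it is $O(l)$. So $\alpha_l(x;\ell_u)/l$ converges. The measures
$\alpha_l(x)/l$ have bounded second moments, and a measure is determined by its
logarithmic potential. Hence they converge weakly to a probability measure
$\rho_x$.

Let $h$ be regular, $n=\lfloor xN\rfloor$, and $c=\int_0^x\rho_{x'}(h)\,dx'$. Remove
every $l$-th site from $[1,n]$. The remaining blocks $B$ are independent, so
$N^{-1}\sum_BF_B(h)$ has variance $O(l/N)$. For fixed $l$, its mean tends to
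$l^{-1}\int_0^x\alpha_l(x';h)\,dx'$, by piecewise continuity and the translation
invariance of $F_B$. Letting $l$ tend to infinity slowly with $N$, we obtain
\[
\Big\|\Big(\frac1N\sum_BF_B(h)-c\Big)\Omega_N\Big\|\to0 .
\]
Now apply Lemma \ref{add} with $\zeta=\Omega$ and $\zeta'=(F_n(h)/N-c)\Omega$, which
belongs to $\cE$ by eq.(\ref{energy}). It gives $\|(F_n(h)/N-c)\Omega_N\|\to0$. By
eq.(\ref{tail}) this extends to all bounded continuous $h$. The monotonicity of
$Y$ follows from Proposition \ref{random}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ag} A. Aggarwal, \emph{Asymptotic scattering relation for the Toda
lattice}, arXiv:2503.08018.

\bibitem{AN} A. Aggarwal, M. Nicoletti, \emph{Hydrodynamic limit of the Toda
lattice}, arXiv:2611.23805.

\bibitem{Ba1} O. Babelon, \emph{On the quantum inverse problem for the closed Toda
chain}, J. Phys. A 37 (2004) 303.

\bibitem{Ba2} O. Babelon, \emph{Equations in dual variables for Whittaker
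functions}, arXiv:math-ph/0307037.

\bibitem{BCDF} B. Bertini, M. Collura, J. De Nardis, M. Fagotti, \emph{Transport in
out-of-equilibrium XXZ chains: exact profiles of charges and currents}, Phys. Rev.
Lett. 117 (2016) 207201.

\bibitem{BDS} C. Boldrighini, R. L. Dobrushin, Yu. M. Sukhov,
\emph{One-dimensional hard rod caricature of hydrodynamics}, J. Stat. Phys. 31
(1983) 577.

\bibitem{BE} V. B. Bulchandani, F. H. L. Essler, \emph{Microscopically exact
transport equation for the quantum Calogero model}, arXiv:2609.03018.

\bibitem{CDY} O. Castro-Alvaredo, B. Doyon, T. Yoshimura, \emph{Emergent
hydrodynamics in integrable quantum systems out of equilibrium}, Phys. Rev. X 6
(2016) 041065.

\bibitem{Ch} P. R. Chernoff, \emph{Essential self-adjointness of powers of
generators of hyperbolic equations}, J. Funct. Anal. 12 (1973) 401.

\bibitem{CS} D. Croydon, M. Sasada, \emph{Generalized hydrodynamic limit for the
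box-ball system}, Commun. Math. Phys. 383 (2021) 427.

\bibitem{DH} B. Doyon, F. H\"ubner, \emph{Towards an ab initio derivation of
generalised hydrodynamics from a gas of interacting wave packets},
arXiv:2307.09307.

\bibitem{DSY} B. Doyon, H. Spohn, T. Yoshimura, \emph{A geometric viewpoint on
generalized hydrodynamics}, Nucl. Phys. B 926 (2018) 570.

\bibitem{Gi} A. Givental, \emph{Stationary phase integrals, quantum Toda lattices,
flag manifolds and the mirror conjecture}, Amer. Math. Soc. Transl. Ser. 2, 180
(1997) 103.

\bibitem{HD} F. H\"ubner, B. Doyon, \emph{Existence and uniqueness of solutions to
the generalized hydrodynamics equation}, arXiv:2411.04922.

\bibitem{KL} S. Kharchev, D. Lebedev, \emph{Integral representations for the
eigenfunctions of quantum open and periodic Toda chains from QISM formalism},
arXiv:hep-th/0007040.

\bibitem{KNS} Y. Komori, M. Noumi, J. Shiraishi, \emph{Kernel functions for
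difference operators of Ruijsenaars type and their applications}, SIGMA 5 (2009)
054.

\bibitem{Ko} K. K. Kozlowski, \emph{Unitarity of the SoV transform for the Toda
chain}, arXiv:1306.4967.

\bibitem{LL} P. D. Lax, C. D. Levermore, \emph{The small dispersion limit of the
Korteweg--de Vries equation. I}, Comm. Pure Appl. Math. 36 (1983) 253.

\bibitem{Sp} H. Spohn, \emph{Hydrodynamic equations for the Toda lattice},
arXiv:2101.06528.

\bibitem{Wa} N. R. Wallach, \emph{Real Reductive Groups II}, Academic Press, 1992,
Chapter 15.

\end{thebibliography}

\end{document}
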